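\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ve}{\varepsilon}
\newcommand{\KK}{\mathcal K}
\newcommand{\FF}{\mathcal F}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Nested vortex polygons and non-uniqueness]{Nested vortex polygons and non-uniqueness of Leray--Hopf solutions in the two-dimensional hypodissipative Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Albritton and Colombo have shown that Leray--Hopf solutions of the planar Navier--Stokes equations with dissipation $(-\Delta)^s$, $0<s<1$, need not be unique if a suitable external force is applied. We remove the force. For every $s\in(0,1)$ we find an initial velocity of finite energy from which a continuum of Leray--Hopf solutions emanates, all of them smooth for positive times. The range of $s$ is optimal. The initial vorticity is concentrated at the vertices of a sequence of regular polygons that shrink to a point, and the instability of each polygon sets off that of the next larger one.
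\end{abstract}
\maketitle

\section{Introduction}

A planar incompressible fluid with fractional viscosity, on which no external force acts, obeys the equations
\begin{equation}\label{ns}
\begin{aligned}
u_t+(u\cdot\nabla)u+\nabla p+\nu(-\Delta)^su&=0,\quad \operatorname{div}u=0 &&\text{in }\R^2\times(0,\infty),\\
u(\cdot,0)&=u_0&&\text{in }\R^2 .
\end{aligned}
\end{equation}
The case $s=1$ is the Navier--Stokes system, and the equations are called \emph{hypodissipative} when $0<s<1$. The vorticity $\omega=\partial_1u_2-\partial_2u_1$ solves
\begin{equation}\label{vort}
\omega_t+u\cdot\nabla\omega+\nu(-\Delta)^s\omega=0,\qquad
u(x)=\frac1{2\pi}\int_{\R^2}\frac{(x-x')^\perp}{|x-x'|^2}\,\omega(x')\,dx',
\end{equation}
where $x^\perp=(-x_2,x_1)$. The value of $\nu>0$ is immaterial, since $\nu^{-1}u(x,t/\nu)$ solves \eqref{ns} with viscosity $1$.

A \emph{Leray--Hopf solution} is a distributional solution of \eqref{ns} which is weakly continuous in time with values in $L^2(\R^2)$ and satisfies
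\begin{equation}\label{energy}
\|u(t)\|_2^2+2\nu\int_0^t\|(-\Delta)^{s/2}u\|_2^2\,dt'\le\|u_0\|_2^2\qquad\text{for all }t>0 .
\end{equation}
Such solutions exist for every divergence-free $u_0\in L^2$. In the plane they are unique if $s\ge1$, see \cite{lions}. Our concern is their uniqueness when $s<1$.

\medskip
Building on the unstable vortex of Vishik \cite{vishik}, Albritton, Bru\'e and Colombo \cite{abc} found two Leray--Hopf solutions of the three-dimensional Navier--Stokes equations with the same datum and the same external force. Albritton and Colombo \cite{ac} did the same in the plane for every $s\in(0,1)$. The force is an essential part of these examples, since it sustains the self-similar flow whose instability is used.

Without a force, convex integration gives non-unique Leray--Hopf solutions on the three-dimensional torus for $s<\frac15$ \cite{cdd} and for $s<\frac13$ \cite{derosa}. In two dimensions it gives non-unique weak solutions for all $s<1$ \cite{luoqu}, but these are not shown to satisfy \eqref{energy}. For $s=1$ in $\R^3$, Hou, Wang and Yang \cite{hwy} have presented a computer-assisted proof of non-uniqueness along the lines proposed by Jia and \v Sver\'ak \cite{js}. To our knowledge, the question has remained open for the unforced planar problem \eqref{ns}. In this paper we answer it for every $s\in(0,1)$.

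\medskip
Our starting point is a configuration used by Guerra and Musso \cite{gm}. They construct Euler flows whose vorticity, in each horizontal plane, is concentrated at the vertices of a small rotating regular polygon, possibly with one more vortex at the center. The symmetry of the polygon reduces their problem to a single core, and in the end to one scalar equation.

Let us take a polygon with $2N$ vertices around a central vortex, and impose only half of its symmetry, the invariance under rotation by $\frac{2\pi}N$. It then consists of two interlaced $N$-gons, through points $z_+$ and $z_-$. Write
\begin{equation}\label{ZW}
z_\pm^N=\pm e^{Z\pm W},
\end{equation}
so that the regular polygon corresponds to $W=0$. For large $N$, in a suitable time variable $\sigma$, the point vortex law becomes
\begin{equation}\label{limit}
\frac{dW}{d\sigma}=\frac i4\,\overline{\tanh W}.
\end{equation}
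The origin is a saddle, which reflects the classical instability of polygons with many sides \cite{havelock}. One branch of its unstable manifold is
\begin{equation}\label{Wstar}
W_*(\sigma)=2\operatorname{artanh}\Big(\frac{1+i}2\,e^{\sigma/4}\Big).
\end{equation}

Now nest infinitely many such polygons, with radii $\lambda^k$ and angular speeds proportional to $16^k$. Each one sees those inside it, very nearly, as a central vortex. A regular polygon does not disturb the symmetry of its neighbors. A polygon that moves along $W_*$, however, gives a small push to the next larger one, which after a delay moves along $W_*$ too. The delays form a convergent series. Hence a perturbation placed arbitrarily deep in the sequence reaches a given polygon in a time that does not depend on the depth.

\medskip
This mechanism leads to our main result.

\begin{theorem}\label{teo1}
Let $0<s<1$ and $\nu=1$. There exists a divergence-free $u_0\in L^2(\R^2)$ whose vorticity $\omega_0$ has compact support, is smooth in $\R^2\setminus\{0\}$ and satisfies
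\[
|\omega_0(x)|\le C|x|^{-2s},
\]
with the following property. For every $t_0>0$, problem \eqref{ns} has a continuum of Leray--Hopf solutions, no two of which coincide on $(0,t_0)$. Each of them is smooth for $t>0$, satisfies \eqref{energy} with equality, and obeys $\|\omega(t)\|_\infty\le C/t$.
\end{theorem}

The vorticity $\omega_0$ lies in $L^q$ for all $1\le q<1/s$, and in the weak space $L^{1/s,\infty}$, which is invariant under the scaling of \eqref{vort}. This integrability cannot be raised to $L^{1/s}$. We record this fact, which follows from the usual weak--strong uniqueness argument.

\begin{theorem}\label{teo2}
Let $0<s<1$ and $\nu=1$. There is $c_s>0$ such that the Leray--Hopf solution is unique whenever $u_0\in L^2$ and
\[
\omega_0=\omega^1+\omega^2,\qquad \|\omega^1\|_{L^{1/s,\infty}}\le c_s,\qquad \omega^2\in L^1\cap L^\infty .
\]
This applies to all $u_0\in L^2$ with $\omega_0\in L^{1/s}$, and to small multiples of the datum in Theorem \ref{teo1}.
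\end{theorem}

The idea that an error can climb through infinitely many scales in finite time goes back to Lorenz \cite{lorenz}. An inverse cascade of another kind was used by Coiculescu and Palasek \cite{cp} to prove non-uniqueness for the three-dimensional Navier--Stokes equations with data in $BMO^{-1}$. For the unforced planar Euler equations, non-uniqueness with unbounded vorticity has very recently been obtained by Coiculescu \cite{coic}, Choi \cite{choi}, and Hou, Qin, Song and Zhang \cite{hqsz}, who also study arrays of vortices in \cite{hqsz2}. These works are the closest to ours, but we do not use their results. They aim at singularities as mild as possible, with vorticity in $L^q$ for large $q$. By Theorem \ref{teo2}, dissipation restores uniqueness once $q\ge1/s$. To overcome it, the rotation speeds must grow at least like the power $r^{-2s}$ of the scale $r$.

\medskip
The solutions of Theorem \ref{teo1}, regarded as independent of $x_3$, also show non-uniqueness on $\R^2\times\mathbb T$ for all $s<1$. Our proof relies on the transport of a nonnegative scalar vorticity, and it does not cover $\R^3$.

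\medskip
The proof of Theorem \ref{teo1} is organized as follows. In Section \ref{sec2} we study one polygon of point vortices in a small external field. The datum and a family of smooth approximations are defined in Section \ref{sec3}. In \cite{gm} the rotation speed is chosen so that the projection of the error on a translation mode vanishes. Here the angle between consecutive polygons is chosen so that the projection on the unstable mode is maximal.

The main difficulty is that at any positive time the deep polygons have turned so often that we know nothing about their shape. In Section \ref{sec4} we show that their vorticity nevertheless stays away from the larger polygons. The argument combines the symmetry with the weak formulation of Delort and Schochet \cite{delort,schochet}, in the spirit of the confinement estimates of \cite{isg}. In Section \ref{sec5} we reduce the problem to a chain of ordinary differential equations. For this we use moment estimates like those of Marchioro and Pulvirenti \cite{mp}, in place of the gluing scheme of \cite{gm}. The chain is solved in Section \ref{sec6}. Appendix \ref{appA} collects standard facts on smooth solutions, and Appendix \ref{appB} contains the proof of Theorem \ref{teo2}.

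\section{Preliminaries on the polygon with a central vortex}\label{sec2}

From now on $s\in(0,1)$ is fixed and $N$ is a large integer. We set
\begin{equation}\label{param}
\lambda=4^{-1/s},\qquad \mu=16\lambda^2<1,\qquad L=\log\frac1\lambda,\qquad T=40L,\qquad \delta=\lambda^N=e^{-LN}.
\end{equation}
Unless otherwise indicated, constants $C$ and those implicit in $O(\cdot)$ depend only on $s$, and $o(1)$ refers to $N\to\infty$. We identify $\R^2$ with $\C$ and write $\rho=\log|x|$, $\rho'=\log|x'|$.

A function or measure is called \emph{symmetric} if it is invariant under rotation by $\frac{2\pi}N$. If $\omega$ is symmetric and $m=\frac1{2\pi}\omega\,dx$, then averaging the Biot--Savart law over these rotations gives
\begin{equation}\label{kernel}
u(x)=\int\KK(x,x')\,dm(x'),\qquad \KK(x,x')=\frac i{\bar x}\,\overline{\Big(\frac{x^N}{x^N-x'^N}\Big)} .
\end{equation}

Consider two $N$-gons of point vortices through $z_+$ and $z_-$, each of total circulation $\pi$, and a central vortex of circulation $\frac{2\pi\mu}{1-\mu}$. In an additional velocity field $i\,\overline{f(x,t)}/\bar x$ they move according to
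\begin{equation}\label{pv}
\frac{dz_\pm}{dt}=\frac i{\bar z_\pm}\,\overline{\Big(\frac{N-1}{4N}+\frac12\,\frac{z_\pm^N}{z_\pm^N-z_\mp^N}+\frac\mu{1-\mu}+f_\pm\Big)},\qquad f_\pm=f(z_\pm,t).
\end{equation}
We use the variables \eqref{ZW}, with
\[
Z=\xi+i\varphi,\qquad W=y+i\vartheta,
\]
and regard them as functions of $\tau=Nt$. A prime on these variables denotes $d/d\tau$. Since $z_\pm^N/(z_\pm^N-z_\mp^N)=\frac12(1\pm\tanh W)$, system \eqref{pv} reads
\begin{equation}\label{pv2}
(Z\pm W)'=i\,e^{-2(\xi\pm y)/N}\,\overline{\big(\alpha\pm\tfrac14\tanh W+f_\pm\big)},\qquad \alpha=\frac12-\frac1{4N}+\frac\mu{1-\mu}.
\end{equation}
For $f=0$, the regular polygon $\xi=W=0$ rotates with speed $\alpha$. The linearization of the equation for $W$ at this solution is $W'=\mathcal LW$, where
\[
\mathcal LW=\frac i4\,\overline W-\frac{2i\alpha}N\,y .
\]
The real-linear map $\mathcal L$ has eigenvalues $\pm g$, with
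\[
g=\frac14\sqrt{1-\frac{8\alpha}N}=\frac14+o(1),
\]
and eigenvectors $1\pm4gi$. We decompose any $V\in\C$ as $V=a[V](1+4gi)+b[V](1-4gi)$, with real coefficients. In particular
\begin{equation}\label{defa}
a[V]=\frac12\Big(\re V+\frac{\im V}{4g}\Big),\qquad a[i\overline V]=\frac12\re\big((1-i)V\big)+o(1)|V| .
\end{equation}

\begin{prop}\label{prop-ode}
Let $f$ be continuous and Lipschitz in $x$, with $|f|\le\delta^{9/10}$ for $N|\rho|\le2$ and $0\le t\le T$. Assume that $\xi(0)=0$ and $|W(0)|\le\delta$. If $N$ is large, the solution of \eqref{pv2} exists for $0\le\tau\le NT$, and there
\begin{gather}
|\xi|\le\frac2N,\qquad |y|\le1,\qquad |\cosh W|\ge\frac12,\label{region}\\
W'=\frac i4\,\overline{\tanh W}+O\Big(\frac1N\Big),\qquad
\varphi'=\alpha+O\Big(\frac{\min\{1,|W|^2\}}N+\delta^{9/10}\Big).\label{rough}
\end{gather}
Whenever $|W|\le1$ we also have
\begin{equation}\label{fine}
W'=\mathcal LW+\frac i2\,\overline{(f_+-f_-)}+O\big(|W|^3+\delta^{9/10}|W|+\delta^{9/5}\big).
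\end{equation}
\end{prop}

\begin{proof}
We use the angular momentum and the energy,
\[
I=\tfrac12\big(|z_+|^2+|z_-|^2\big)=e^{2\xi/N}\cosh\frac{2y}N,\qquad H=\log|\cosh W|+4\alpha\xi .
\]
As long as $|\xi|\le1$, $|y|\le1$ and $|\cosh W|\ge\frac12$, the function $\tanh W$ is bounded, and \eqref{pv2} gives
\[
I'=\frac1N\im(f_++f_-),\qquad H'=2\sum_\pm\re\Big[\big(\alpha\pm\tfrac14\tanh W\big)(Z\pm W)'\Big]=O(\delta^{9/10}).
\]
Hence $I=1+O(\delta^{9/10})$ and $H=O(N\delta^{9/10})$. The first relation yields
\begin{equation}\label{xi}
e^{-2\xi/N}=\cosh\frac{2y}N+O(\delta^{9/10}),
\end{equation}
so that $|\xi|\le2/N$. The second then yields
\[
\sinh^2y+\cos^2\vartheta=|\cosh W|^2=1+O(1/N).
\]
Since $\sinh1>1$, the solution cannot reach the boundary of the region considered, and \eqref{region} follows. Taking the sum and the difference of the two equations \eqref{pv2}, we obtain
\begin{align*}
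Z'&=ie^{-2\xi/N}\Big(\alpha\cosh\frac{2y}N-\frac14\sinh\frac{2y}N\;\overline{\tanh W}\Big)+O(\delta^{9/10}),\\
W'&=ie^{-2\xi/N}\Big(\frac14\cosh\frac{2y}N\;\overline{\tanh W}-\alpha\sinh\frac{2y}N+\frac12e^{-2y/N}\bar f_+-\frac12e^{2y/N}\bar f_-\Big).
\end{align*}
Together with \eqref{xi}, these give \eqref{rough} and \eqref{fine}.
\end{proof}

The push that a polygon exerts on its neighbor will be measured by the number
\begin{equation}\label{defF}
\FF=(1-i)\int_{\R}e^{-\kappa\sigma}\sinh W_*(\sigma)\,d\sigma,\qquad
\kappa=\frac1{64}-\frac{15}{16}\,i\,\Big(\frac12+\frac\mu{1-\mu}\Big).
\end{equation}
Note that $\FF$ and $\kappa$ do not depend on $N$.

\begin{prop}\label{prop-sep}
For $A>0$, the function $W_*(\sigma+4\log A)$ is the only solution of \eqref{limit} with $e^{-\sigma/4}W\to A(1+i)$ as $\sigma\to-\infty$. Moreover
\begin{equation}\label{sinh}
\sinh W_*(\sigma)=\frac{(1+i)\,e^{\sigma/4}}{1-\frac i2e^{\sigma/2}}\qquad\text{and}\qquad\FF\neq0 .
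\end{equation}
\end{prop}

\begin{proof}
In terms of $w=\tanh(W/2)$, equation \eqref{limit} is
\[
\frac{dw}{d\sigma}=\frac{i\bar w}4\,\frac{1-w^2}{1+\bar w^2}.
\]
On the line $(1+i)\R$ we have $i\bar w=w$ and $\bar w^2=-w^2$, so the right-hand side equals $w/4$. Thus $W_*$ is a solution. The uniqueness statement holds because the unstable manifold of the origin is one-dimensional. The formula for $\sinh W_*$ follows from $\sinh W=2w/(1-w^2)$. Finally, let $\gamma=\frac12-2\kappa$, so that $0<\re\gamma<1$. The substitution $X=e^{\sigma/2}$ leads to Euler's integral
\[
\FF=4\int_0^\infty\frac{X^{\gamma-1}}{1-\frac i2X}\,dX=\frac{4\pi\,(-i/2)^{-\gamma}}{\sin\pi\gamma}\ne0 .\qedhere
\]
\end{proof}

\section{The initial datum and the approximating solutions}\label{sec3}

The construction involves a second parameter $\ve>0$, which is taken small after $N$ has been chosen. We work with the viscosity $\nu=\ve$, and return to $\nu=1$ at the very end.

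\subsection{Choice of the angle}
We define a time $\tau_*$ and an angle $\beta$ by
\begin{equation}\label{taubeta}
\frac{\mu\,|\FF|}{32}\,\delta\,e^{\frac{15}{16}g\tau_*}=1,\qquad \beta=-\frac{15}{16}\,\alpha\,\tau_*-\arg\FF .
\end{equation}
Each polygon will lose its symmetry at about the time $\tau_*$, measured on its own clock. For large $N$,
\begin{equation}\label{tausize}
C^{-1}\delta^{-16/15}\le e^{g\tau_*}\le C\delta^{-16/15},\qquad \tau_*=\Big(\frac{64}{15}+o(1)\Big)LN,\qquad 8\tau_*\le NT .
\end{equation}

\subsection{The nested polygons}
Fix a smooth radial function $U\ge0$, supported in the unit disc, with $\int U=1$. Write $U_{P,r}(x)=r^{-2}U((x-P)/r)$. For $k\ge0$, the $k$-th polygon is
\begin{equation}\label{poly}
\Omega_k=\frac{\pi\mu^k}N\sum_{j=1}^{2N}U_{P_{k,j},\,\ve\lambda^k},\qquad P_{k,j}=\lambda^ke^{i(k\beta+j\pi)/N}.
\end{equation}
Its circulation is $2\pi\mu^k$. The datum is
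\begin{equation}\label{datum}
\omega_0=\sum_{k\ge0}\Omega_k-\Omega^-,\qquad \Omega^-=\frac{2\pi}{1-\mu}\,U_{0,1/\ve}.
\end{equation}
The only role of $\Omega^-$ is to make the total circulation vanish, so that the energy is finite. For small $\ve$ we have $0\le\Omega^-\le\ve$.

\subsection{The approximating solutions}
Let $K\ge2$ and $\theta\in[0,1]$. We define $\Omega_K^\theta$ as in \eqref{poly}, with the vertices $P_{K,j}$ replaced by
\[
P_{K,j}\exp\Big(\frac{(-1)^j}N\,\theta\,(1+4gi)\,e^{-g\tau_*}\Big).
\]
We replace the polygons beyond the $K$-th by a central vortex with the same circulation, and set
\begin{equation}\label{approx}
\omega_0^{K,\theta}=\Omega^+-\Omega^-,\qquad
\Omega^+=\sum_{k<K}\Omega_k+\Omega_K^\theta+\frac{2\pi\mu^{K+1}}{1-\mu}\,U_{0,\lambda^{K+2}} .
\end{equation}
These functions are smooth and symmetric, have zero mean, and are supported in a fixed disc. Since $\mu^k\lambda^{-2k}=16^k=\lambda^{-2sk}$, they satisfy
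\begin{equation}\label{point}
|\omega_0^{K,\theta}(x)|\le C_{N,\ve}\,|x|^{-2s}.
\end{equation}
Thus $\omega_0^{K,\theta}\to\omega_0$ in $L^q$ for $1\le q<1/s$ as $K\to\infty$, uniformly in $\theta$. As we may take $q>1$, the velocities satisfy
\begin{equation}\label{L2conv}
u_0^{K,\theta}\to u_0\quad\text{in }L^2(\R^2),\ \text{uniformly in }\theta .
\end{equation}

Let $\omega=\omega^{K,\theta}$ be the global smooth solution of \eqref{vort} with datum \eqref{approx}, see Appendix \ref{appA}, and let $u$ be its velocity. We write $\omega=\omega^+-\omega^-$, where $\omega^\pm$ solve the linear equation
\[
\omega^\pm_t+u\cdot\nabla\omega^\pm+\ve(-\Delta)^s\omega^\pm=0,\qquad\omega^\pm(\cdot,0)=\Omega^\pm .
\]
Both functions are symmetric and nonnegative, and $\omega^-\le\ve$.

\subsection{The variables of level $k$}
For $0\le k\le K$, the functions
\[
16^{-k}\,\omega^\pm(\lambda^kx,16^{-k}t)
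\]
solve the same system with the same viscosity, because $\lambda^{-2s}=16$. We call these the variables of level $k$, and we put
\[
m=m^{(k)}_t=\frac1{2\pi}\,16^{-k}\,\omega^+(\lambda^kx,16^{-k}t)\,dx .
\]
Initially, the $(k+j)$-th polygon has radius $\lambda^j$ and mass $\mu^j$ for this measure. All the estimates below are uniform in $k$, $K$, $\theta$ and $t\in[0,T]$. We write $O_N(\ve)$ for a quantity bounded by $C_N\,\ve$.

Let $u^-$ be the velocity of the rescaled $\omega^-$. By \eqref{kernel} and scaling, for $N\ge3$,
\[
|u^-(x)|\le\frac\ve{2\pi}\int_{\R^2}\frac{|x|^{N-1}}{|x^N-x'^N|}\,dx'=C_N\,\ve\,|x| ;
\]
this gain from symmetry appears in \cite{ej}. Let $\phi(x,t)$ be a symmetric test function with
\[
|\phi|+(1+|x|)|\nabla\phi|+|D^2\phi|\le\frac{C_\phi}{1+|x|^2}.
\]
The integral formula for $(-\Delta)^s$ shows that $|(-\Delta)^s\phi|\le CC_\phi(1+|x|^2)^{-1}$. Therefore
\begin{equation}\label{weak}
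\frac d{dt}\int\phi\,dm=\int\phi_t\,dm+\iint\nabla\phi(x)\cdot\KK(x,x')\,dm(x)\,dm(x')+\mathcal E_\phi,
\end{equation}
where the dissipation and $u^-$ only contribute the error
\[
|\mathcal E_\phi|\le C_NC_\phi\,\ve\,M(t),\qquad M(t)=\int\frac{dm_t}{1+|x|^2}.
\]

\section{Estimate of the vorticity between the polygons}\label{sec4}

Let $\phi=\phi(\rho)$ be radial and put $F(\rho)=e^{-2\rho}\,\partial_\rho\phi$. Then
\[
\nabla\phi(x)\cdot\KK(x,x')=F(\rho)\,\im\frac{x^N}{x^N-x'^N}.
\]
The last factor is antisymmetric in $(x,x')$. The map $\zeta\mapsto1/(1-\zeta)$ sends the circle $|\zeta|=e^c$ to a circle of radius $1/(2|\sinh c|)$ centered on the real axis. Since $m\ge0$, we deduce from \eqref{weak} that
\begin{equation}\label{radial}
\Big|\frac d{dt}\int\phi\,dm\Big|\le\frac14\iint\frac{|F(\rho)-F(\rho')|}{\sinh(N|\rho-\rho'|)}\,dm(x)\,dm(x')+|\mathcal E_\phi| .
\end{equation}
This inequality uses no information on the shape of the vorticity.

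\begin{lemma}\label{lem-mass}
If $N$ is large and $\ve$ is small, then $M(t)\le C$ for $0\le t\le T$.
\end{lemma}

\begin{proof}
At $t=0$ we have $M\le\frac1{1-\mu}+C\sum_{j\ge1}\mu^{-j}\lambda^{2j}\le C$. Take $\phi=(1+e^{2\rho})^{-1}$, for which $F=-2\phi^2$. Since $|\partial_\rho\log\phi|\le2$,
\[
|F(\rho)-F(\rho')|\le4\,\phi(\rho)\phi(\rho')\sinh(2|\rho-\rho'|)\le\frac8N\,\phi(\rho)\phi(\rho')\sinh(N|\rho-\rho'|).
\]
So \eqref{radial} gives $dM/dt\le\frac2NM^2+C_N\,\ve M$, and the claim follows.
\end{proof}

For an interval $J$ we abbreviate $m(\{\rho\in J\})$ to $m(J)$. Lemma \ref{lem-mass} implies
\begin{equation}\label{local}
\int e^{-2|\rho-\rho'|}\,dm(x')\le C\qquad\text{for }|\rho|\le2L .
\end{equation}
Let $\phi$ be a fixed smooth radial function that vanishes for large $|x|$, with $\partial_\rho\phi$ supported in $J\subset[-2L,2L]$. Then $F$ is Lipschitz and supported in $J$. Using $c/\sinh(Nc)\le CN^{-1}e^{-2c}$ for $c>0$, together with \eqref{radial} and \eqref{local}, we get
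\begin{equation}\label{flux}
\Big|\frac d{dt}\int\phi\,dm\Big|\le\frac{C_\phi}N\,m(J)+O_N(\ve).
\end{equation}
We now show that an annulus which is empty at $t=0$ remains empty up to any power of $\delta$.

\begin{prop}\label{prop-gap}
Let $n\ge1$. The following holds if $N$ is large in terms of $n$, and $\ve$ is small. Let $j_1<j_2$ be integers in $[-2,2]$, and set
\[
J_l=\Big[j_1L+\frac{lL}{100},\ j_2L-\frac{lL}{100}\Big],\qquad l=1,\dots,5 .
\]
If $m_0(J_1)=0$, then $m_t(J_5)\le\delta^n$ for $0\le t\le T$.
\end{prop}

\begin{proof}
We first apply \eqref{flux} to a cut-off function supported in $J_1$ and equal to $1$ on $J_2$. This gives $m_t(J_2)\le C/N$. Combining this bound with \eqref{local}, we find that
\begin{equation}\label{small}
\int e^{-N|\rho-\rho'|}\,dm(x')\le m(J_2)+Ce^{-(N-2)L/100}\le\frac CN\qquad\text{for }\rho\in J_3 .
\end{equation}

Next we take a smooth function $\chi\ge0$, supported in $J_4$ and equal to $(n+1)L$ on $J_5$, and we put
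\[
\phi=e^{N\chi}-1,\qquad \psi=e^{N\chi}\,\mathbf 1_{J_3}.
\]
The function $F$ is now supported in $J_4$, with $|F|\le C_nNe^{N\chi}$ and $|\partial_\rho F|\le C_nN^2e^{N\chi}$. Over an interval of length $1/N$, the function $e^{N\chi}$ varies by a factor at most $C_n$. We use the bound on $\partial_\rho F$ when $|\rho-\rho'|\le1/N$, and the bound on $F$ otherwise. In both cases
\[
\frac{|F(\rho)-F(\rho')|}{\sinh(N|\rho-\rho'|)}\le C_nN\big(\psi(\rho)+\psi(\rho')\big)e^{-N|\rho-\rho'|}.
\]
By \eqref{radial} and \eqref{small}, the factor $N$ cancels:
\[
\frac d{dt}\int\phi\,dm\le C_n\int\psi\,dm+O_N(\ve)\le C_n\Big(1+\int\phi\,dm\Big).
\]
Since $\int\phi\,dm_0=0$, we have $\int\phi\,dm_t\le C_n$ for $t\le T$. On $J_5$ we have $\phi=\delta^{-n-1}-1$, and the proposition follows.
\end{proof}

At every level $k$, Proposition \ref{prop-gap} applies with $(j_1,j_2)=(-1,0)$ and $(0,1)$. Thus
\begin{equation}\label{gaps}
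m_t\big(\{\tfrac1{20}L\le|\rho|\le\tfrac{19}{20}L\}\big)\le2\delta^n .
\end{equation}
At level $K$ it also applies with $(j_1,j_2)=(-2,0)$. We divide the plane into three regions,
\[
\mathcal I=\{\rho<-\tfrac{19}{20}L\},\qquad\mathcal A=\{|\rho|\le\tfrac{19}{20}L\},\qquad\mathcal O=\{\rho>\tfrac{19}{20}L\}.
\]
Apply \eqref{flux} to a function equal to $1$ for $\rho\le-\frac9{10}L$ and to $0$ for $\rho\ge-\frac1{10}L$. In view of \eqref{gaps}, for small $\ve$ we obtain
\begin{equation}\label{inner}
m_t(\mathcal I)=\frac\mu{1-\mu}+O(\delta^n).
\end{equation}

\section{The reduced system}\label{sec5}

In this section $n\ge3$ is a number, depending only on $s$, that will be fixed in the proof of Proposition \ref{prop-red}. Let $v$ be the velocity generated by the restriction of $m$ to $\mathcal I\cup\mathcal O$. By \eqref{kernel},
\[
v(x,t)=\frac i{\bar x}\,\overline{\Big(\frac\mu{1-\mu}+f_k(x,t)\Big)},
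\]
where
\begin{equation}\label{deff}
f_k(x,t)=m(\mathcal I)-\frac\mu{1-\mu}+\int_{\mathcal I}\frac{x'^N}{x^N-x'^N}\,dm(x')+\int_{\mathcal O}\frac{x^N}{x^N-x'^N}\,dm(x').
\end{equation}
Lemma \ref{lem-mass} and \eqref{inner} give
\begin{equation}\label{vbound}
|v|+|\nabla v|\le C\quad\text{for }|\rho|\le\frac L5,\qquad |f_k|\le C\delta^{19/20}\le\delta^{9/10}\quad\text{for }N|\rho|\le2 .
\end{equation}
We \emph{define} $(Z_k,W_k)$, and with it $z_\pm$, as the solution of \eqref{pv2} with $f=f_k$ and
\begin{equation}\label{initial}
Z_k(0)=ik\beta,\qquad W_k(0)=0\ \text{ if }k<K,\qquad W_K(0)=\theta\,(1+4gi)\,e^{-g\tau_*}.
\end{equation}
At $t=0$, the two $N$-gons through $z_\pm$ consist of the centers of the cores of the $k$-th polygon. By \eqref{tausize} and \eqref{vbound}, Proposition \ref{prop-ode} applies. The next result says that the vorticity follows these point vortices. To state it we introduce
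\[
\dd(x,x')=N\min_j\big|x-e^{2\pi ij/N}x'\big|,\qquad B_\pm(r)=\{x:\dd(x,z_\pm(t))<r\}.
\]

\begin{prop}\label{prop-red}
Let $h>0$ be a sufficiently small constant. If $N$ is large and $\ve$ is small, then for $0\le t\le T$
\[
\sum_\pm\Big(\int_{B_\pm(h)}\dd(x,z_\pm)^2\,dm+\big|m(B_\pm(h))-\tfrac12\big|\Big)+m\big(\mathcal A\setminus(B_+(h)\cup B_-(h))\big)\le\delta^6 .
\]
\end{prop}

\begin{proof}
We need two properties of the kernel for $x,x'\in\mathcal A$. Let $\zeta=x'/x$. First, if $\dd(x,x')\ge c>0$, then $|1-\zeta^N|$ is bounded below by a multiple of $\max\{1,|\zeta|^N\}$. Hence
\begin{equation}\label{K1}
|\KK|+N^{-1}|\nabla\KK|\le C_c\qquad\text{if }\dd(x,x')\ge c .
\end{equation}
Second, the function $\frac1{1-\zeta^N}-\frac1{N(1-\zeta)}$ is holomorphic and uniformly bounded for $|\zeta-1|\le1/N$, and it equals $\frac{N-1}{2N}$ at $\zeta=1$. Hence there is $c_0>0$ such that, for $N|x-x'|\le c_0$,
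\begin{equation}\label{K2}
\KK(x,x')=\frac{(x-x')^\perp}{N|x-x'|^2}+\KK_0(x,x'),\qquad|\KK_0|+N^{-1}|\nabla\KK_0|\le C .
\end{equation}
In this notation \eqref{pv} is
\begin{equation}\label{pv3}
\frac{dz_\pm}{dt}=\tfrac12\KK_0(z_\pm,z_\pm)+\tfrac12\KK(z_\pm,z_\mp)+v(z_\pm,t).
\end{equation}

By \eqref{region}, $|z_+^N-z_-^N|=2e^\xi|\cosh W|\ge\frac12$. So $\dd(z_+,z_-)$ is bounded below. We take $h$ so small that
\[
\dd(z_+,z_-)\ge10h,\qquad 10h\le c_0,\qquad B_\pm(3h)\subset\{N|\rho|\le2\}.
\]
Let $\eta_\pm$ be smooth cut-off functions of $\dd(x,z_\pm)$, equal to $1$ on $B_\pm(2h)$ and to $0$ outside $B_\pm(3h)$. Let $\eta_0$ be a radial cut-off function, equal to $1$ for $|\rho|\le L/10$ and to $0$ for $|\rho|\ge L/5$. We set
\[
\Phi=\sum_\pm\eta_\pm\,\dd(x,z_\pm)^2+\eta_0\,(1-\eta_+-\eta_-),\qquad
G(t)=\delta^n+\int\Phi\,dm+\sum_\pm\Big|\int\eta_\pm\,dm-\frac12\Big| .
\]
Let $m_\pm$ be the restriction of $m$ to $B_\pm(h)$, and let $m_r$ be its restriction to the rest of $\mathcal A$. By \eqref{gaps},
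\begin{equation}\label{G}
m_r(\C)+\big|m_\pm(\C)-\tfrac12\big|+\int\dd(x,z_\pm)^2\,dm_\pm\le CG\le C .
\end{equation}

We claim that, for $\phi\in\{\Phi,\eta_+,\eta_-\}$,
\begin{equation}\label{claim}
\Big|\frac d{dt}\int\phi\,dm\Big|\le CN\,G+O_N(\ve),
\end{equation}
with $C$ independent of $n$. By \eqref{weak},
\[
\frac d{dt}\int\phi\,dm=\int(\phi_t+v\cdot\nabla\phi)\,dm+\frac12\iint_{\mathcal A\times\mathcal A}H_\phi\,dm\,dm+O_N(\ve),
\]
where $H_\phi(x,x')=\nabla\phi(x)\cdot\KK(x,x')+\nabla\phi(x')\cdot\KK(x',x)$. This function is unchanged if $x$ or $x'$ alone is rotated by $\frac{2\pi}N$, so we may always choose nearest representatives. We have
\[
|\phi_t|+|\nabla\phi|\le CN,\qquad|D^2\phi|\le CN^2 .
\]
The singular term in \eqref{K2} is antisymmetric and carries a factor $1/N$. Therefore $|H_\phi|\le CN$ on $\mathcal A\times\mathcal A$, and all the terms that involve $m_r$ are $O(NG)$. Since $\eta_\pm$ are locally constant in $(x,t)$ on $B_+(h)\cup B_-(h)$, this proves \eqref{claim} for $\phi=\eta_\pm$.

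For $\phi=\Phi$ we have $\Phi=N^2|x-z_\pm|^2$ on the component of $B_\pm(h)$ that contains $z_\pm$. There the singular term in \eqref{K2} makes no contribution to $H_\Phi$, because $(x-x')\cdot(x-x')^\perp=0$. With $x$, $x'$ represented in these components, the terms that remain are
\[
\sum_\pm\int2N^2(x-z_\pm)\cdot\Big[v(x,t)+\int\KK_0(x,x')\,dm_\pm(x')+\int\KK(x,x')\,dm_\mp(x')-\frac{dz_\pm}{dt}\Big]\,dm_\pm(x).
\]
By \eqref{vbound}, \eqref{K1}--\eqref{G} and the Cauchy--Schwarz inequality, the bracket is $O(\dd(x,z_\pm)+G^{1/2})$. Since $N^2|x-z_\pm|=N\dd(x,z_\pm)$, the sum is $O(NG)$. The claim is proved.

At $t=0$ we have $G=\delta^n+O_N(\ve)$. For small $\ve$, \eqref{claim} and Gronwall's inequality give
\[
G(t)\le2\delta^ne^{C_1NT}=2\,\delta^{\,n-40C_1},
\]
where $C_1$ does not depend on $n$. We fix $n=40C_1+7$ and conclude by \eqref{G}.
\end{proof}

We can now express the field $f_k$ through the two neighboring polygons.

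\begin{prop}\label{prop-f}
Let $1\le k\le K$, $N|\rho|\le2$ and $\tau=Nt\le\tau_*/2$. Then
\begin{equation}\label{fexp}
f_k(x,t)=\mu\delta\,x^{-N}\big(e^{Z_{k+1}}\sinh W_{k+1}\big)(16\tau)+\frac\delta\mu\,x^N\big(e^{-Z_{k-1}}\sinh W_{k-1}\big)\Big(\frac\tau{16}\Big)+O(\delta^{19/10}),
\end{equation}
where the first term is absent if $k=K$.
\end{prop}

\begin{proof}
The constant term in \eqref{deff} is $O(\delta^3)$ by \eqref{inner}. Suppose that $k<K$. In the integral over $\mathcal I$ we put $x'=\lambda x''$, which turns $m^{(k)}_t$ into $\mu\,m^{(k+1)}_{16t}$. By \eqref{tausize} we have $16t\le T$, so Proposition \ref{prop-red} is available at level $k+1$.

The points $x''\in\mathcal I$ contribute $O(\delta^{39/20})$. The points $x''\in\mathcal A$ outside the sets $B_\pm(h)$ contribute $O(\delta^6)$. On $B_\pm(h)$ the integrand equals
\[
\delta\,x^{-N}z_\pm^N+O\big(\delta\,\dd(x'',z_\pm)+\delta^2\big).
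\]
Since $\frac12(z_+^N+z_-^N)=e^Z\sinh W$, we obtain the first term in \eqref{fexp}. If $k=K$, Proposition \ref{prop-gap} with $(j_1,j_2)=(-2,0)$ shows that the whole integral over $\mathcal I$ is $O(\delta^{39/20})$.

In the integral over $\mathcal O$ we put $x'=x''/\lambda$, which turns $m^{(k)}_t$ into $\mu^{-1}m^{(k-1)}_{t/16}$. By Lemma \ref{lem-mass}, the points $x''\in\mathcal O$ contribute $O(\delta^{39/20})$. The rest is treated as before. The leading part of the integrand is now $-\delta x^Nz_\pm^{-N}$, and $\frac12(z_+^{-N}+z_-^{-N})=-e^{-Z}\sinh W$.
\end{proof}

\section{Solving the reduced system}\label{sec6}

We begin with a bound that holds at every level $0\le k\le K$:
\begin{equation}\label{crude}
|W_k(\tau)|\le C\delta^{9/10}e^{g\tau}\le C\delta^{11/30}\qquad\text{for }0\le\tau\le\tau_*/2 .
\end{equation}
Indeed, as long as $|W_k|\le\delta^{3/10}$, equation \eqref{fine} gives
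\begin{equation}\label{lin}
W_k'=\mathcal LW_k+O(\delta^{9/10}).
\end{equation}
This implies the first inequality in \eqref{crude}, and the second follows from \eqref{tausize}. As $\frac{11}{30}>\frac3{10}$, both \eqref{crude} and \eqref{lin} hold on all of $[0,\tau_*/2]$.

We measure how strongly the $k$-th polygon has been excited by the number
\[
A_k=e^{g\tau_*/2}\,a\big[W_k(\tau_*/2)\big].
\]
This number determines the way in which the polygon leaves its equilibrium.

\begin{prop}\label{prop-dep}
Assume that $\frac12\le A_k\le2$. Then
\begin{equation}\label{dom}
|\sinh W_k(\tau_*+\sigma)|\le C\min\{1,e^{g\sigma}\}+C\delta^{9/10}\qquad\text{for }0\le\tau_*+\sigma\le NT .
\end{equation}
Moreover, uniformly for $\sigma$ in any fixed bounded interval,
\begin{equation}\label{conv}
W_k(\tau_*+\sigma)=W_*(\sigma+4\log A_k)+o(1),\qquad Z_k(\tau_*+\sigma)=i\big(k\beta+\alpha(\tau_*+\sigma)\big)+o(1).
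\end{equation}
\end{prop}

\begin{proof}
We drop the index $k$ and write $E=e^{g(\tau-\tau_*)}$. On $[0,\tau_*/2]$ we use \eqref{lin}, integrating the stable component forward from $0$ and the unstable component backward from $\tau_*/2$. This gives
\begin{equation}\label{early}
|W-A(1+4gi)E|\le C\delta^{9/10}\qquad\text{for }\tau\le\tau_*/2 .
\end{equation}

For $\tau\ge\tau_*/2$ we have $E\ge C^{-1}\delta^{8/15}$. As long as $|W|\le5E\le1$, equation \eqref{fine} gives $W'=\mathcal LW+O(E^3+\delta^{9/10})$. Integrating both components forward from $\tau_*/2$, we find
\begin{equation}\label{late}
|W-A(1+4gi)E|\le CE\,\big(E^2+\delta^{11/30}\big).
\end{equation}
Since $|A(1+4gi)|<3$, the assumption $|W|\le5E$ persists until $E$ reaches a small constant $c_1>0$. So \eqref{late} holds up to that time. For later times we use $|\sinh W|\le\cosh y\le C$. This proves \eqref{dom}.

To prove the first relation in \eqref{conv}, take any sequence of such solutions with $N\to\infty$ and $A\to A_\infty$. By \eqref{region}, \eqref{rough} and \eqref{late}, a subsequence of $W(\tau_*+\cdot)$ converges locally uniformly on $\R$ to a solution of \eqref{limit}. By \eqref{late}, the limit equals $A_\infty(1+i)e^{\sigma/4}+O(e^{3\sigma/4})$ as $\sigma\to-\infty$. Proposition \ref{prop-sep} identifies it with $W_*(\sigma+4\log A_\infty)$.

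Finally, \eqref{early} and \eqref{late} show that $\int_0^{\tau_*+\sigma}\min\{1,|W|^2\}\,d\tau\le C(1+|\sigma|)$. The second relation in \eqref{conv} then follows from \eqref{region} and \eqref{rough}.
\end{proof}

The next proposition shows how the excitation passes from one polygon to the next larger one. This is where the choice \eqref{taubeta} is used.

\begin{prop}\label{prop-trans}
We have $A_K=\theta+o(1)$. If $1\le k<K$ and $\frac12\le A_{k+1}\le2$, then
\[
A_k=\Psi(A_{k+1})+o(1),\qquad\text{where}\quad\Psi(A)=\re\big(A^{4\kappa}\big).
\]
The errors are uniform in $k$ and $K$.
\end{prop}

\begin{proof}
By \eqref{crude}, for $\tau\le\tau_*/2$ we have $|W_{k-1}(\tau/16)|\le C\delta^{9/10-1/30}$. The second term in \eqref{fexp} is therefore $O(\delta^{9/5})$. Evaluating \eqref{fexp} at $z_\pm$, we get
\[
\tfrac12(f_+-f_-)=\mu\delta\,Q(\tau)+O(\delta^{9/5}),
\]
where $Q=0$ if $k=K$, and otherwise
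\[
Q(\tau)=e^{Z_{k+1}(16\tau)-Z_k(\tau)}\,\sinh W_{k+1}(16\tau)\,\cosh W_k(\tau).
\]
We insert this in \eqref{fine} and integrate the unstable component over $[0,\tau_*/2]$. By \eqref{tausize} and \eqref{crude}, the error terms contribute to $A_k$ at most
\[
Ce^{g\tau_*}\int_0^{\tau_*/2}e^{-g\tau}\big(|W_k|^3+\delta^{\frac9{10}}|W_k|+\delta^{\frac95}\big)\,d\tau
\le C\delta^{-\frac{16}{15}}\big(\delta^{\frac{27}{10}-\frac{16}{15}}+N\delta^{\frac95}\big)=o(1).
\]
Thus
\[
A_k=e^{g\tau_*}a[W_k(0)]+\mu\delta\,e^{g\tau_*}\int_0^{\tau_*/2}e^{-g\tau}\,a\big[i\,\overline{Q(\tau)}\big]\,d\tau+o(1).
\]
For $k=K$ this is $\theta+o(1)$, by \eqref{initial}.

Let $k<K$, so that $W_k(0)=0$. We substitute $16\tau=\tau_*+\sigma$ and use the definition of $\tau_*$ to obtain
\begin{equation}\label{Ak}
A_k=\frac2{|\FF|}\int_{-\tau_*}^{7\tau_*}e^{-g\sigma/16}\,a\Big[i\,\overline{Q\big(\tfrac{\tau_*+\sigma}{16}\big)}\Big]\,d\sigma+o(1).
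\end{equation}
By \eqref{region} and \eqref{dom}, the integrand is bounded by
\[
Ce^{-|\sigma|/100}+C\delta^{9/10}e^{-g\sigma/16}.
\]
The integral of the second term is $O(\delta^{9/10-1/15})$. It therefore suffices to compute the integrand for bounded $\sigma$.

For $\tau\le\tau_*/2$, \eqref{region}, \eqref{rough} and \eqref{crude} give $Z_k(\tau)=i(k\beta+\alpha\tau)+o(1)$ and $\cosh W_k=1+o(1)$. Using \eqref{conv} at level $k+1$ and the definition of $\beta$, we find
\[
Z_{k+1}(16\tau)-Z_k(\tau)=i\Big(\beta+\frac{15}{16}\alpha(\tau_*+\sigma)\Big)+o(1)=i\Big(\frac{15}{16}\alpha\sigma-\arg\FF\Big)+o(1).
\]
With \eqref{defa} and \eqref{defF}, formula \eqref{Ak} becomes
\[
A_k=\re\Big[\frac{1-i}{\FF}\int_\R e^{-\kappa\sigma}\sinh W_*(\sigma+4\log A_{k+1})\,d\sigma\Big]+o(1)=\re\big(A_{k+1}^{4\kappa}\big)+o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1}]
The function $\Psi$ does not depend on $N$. It satisfies $\Psi(1)=1$, and its derivative at $1$ is $4\re\kappa=\frac1{16}$. We fix $\ell\in(0,\frac1{10})$ such that
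\[
|\Psi(A)-1|\le\frac\ell2\qquad\text{whenever }|A-1|\le\ell .
\]
Let $\theta=1$, and let $N$ be so large that the errors in Proposition \ref{prop-trans} are below $\ell/2$. By downward induction on $k$,
\[
|A_k-1|\le\ell\qquad\text{for all }1\le k\le K\text{ and all }K .
\]
For such values of $A_k$, \eqref{sinh} and \eqref{conv} give
\begin{equation}\label{broken}
\big|e^{Z_k}\sinh W_k\big|(\tau_*)=\frac{\sqrt2\,A_k}{(1+A_k^4/4)^{1/2}}+o(1)\ge\frac{11}{10}.
\end{equation}

We translate this into a statement about the vorticity, in the original variables. Let $\chi$ be a smooth cut-off function, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. For a solution $\omega$ we define
\[
S_k[\omega]=\frac1{2\pi\mu^k}\Big|\int_{\R^2}\chi\Big(N\log\frac{|x|}{\lambda^k}\Big)\Big(\frac x{\lambda^k}\Big)^N\omega(x,t_k)\,dx\Big|,\qquad t_k=\frac{\tau_*}{16^kN}.
\]
The part $\omega^-$ contributes $O(\ve)$. Hence Proposition \ref{prop-red} shows that $S_k[\omega^{K,1}]$ differs from the left-hand side of \eqref{broken} by $O(\delta^3+\ve)$. We now fix $N$ and then $\ve$, and we conclude that
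\[
S_k[\omega^{K,1}]\ge1\qquad\text{for all }1\le k\le K .
\]
For $\theta=0$, on the other hand, the datum \eqref{approx} is invariant under rotation by $\frac\pi N$, and so is the smooth solution. This rotation changes the sign of $x^N$. Therefore
\[
S_k[\omega^{K,0}]=0 .
\]

Given $t_0>0$, choose $k\ge1$ with $t_k<t_0$, and let $c\in[0,1]$. Smooth solutions depend continuously on their data. So for each $K>k$ there is $\theta_K\in[0,1]$ such that $S_k[\omega^{K,\theta_K}]=c$. By \eqref{L2conv} and Lemma \ref{lem-comp}, a subsequence of these solutions converges, locally uniformly for $t>0$ together with all derivatives, to a Leray--Hopf solution with datum $u_0$. The limit is smooth for $t>0$ and satisfies the energy equality. Its vorticity $\omega^c$ satisfies
\[
S_k[\omega^c]=c .
\]
Different values of $c$ thus give solutions that differ at the time $t_k<t_0$.

To bound the vorticity at time $t$, we split the datum at the radius $R=t^{1/(2s)}$. By \eqref{point}, \eqref{nash} and the maximum principle,
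\[
\|\omega^{K,\theta}(t)\|_\infty\le C_{N,\ve}\big(t^{-1/s}R^{2-2s}+R^{-2s}\big)=\frac{2C_{N,\ve}}t ,
\]
and this bound passes to the limit. Finally, we replace $u$ by $\ve^{-1}u(x,t/\ve)$. The viscosity becomes $1$, and the solutions differ at the time $\ve t_k<t_0$.
\end{proof}

\begin{remark}\em
The hypothesis $s<1$ enters through the inequality $\mu<1$ in \eqref{param}. It allows all the polygons to have the same large Reynolds number while their circulations remain summable.
\end{remark}

\appendix

\section{}\label{appA}

We recall some standard facts. Let $u$ be smooth, bounded and divergence-free. The linear equation
\[
w_t+u\cdot\nabla w+\nu(-\Delta)^sw=0
\]
preserves the sign and the integral of $w$, and it does not increase any $L^q$ norm, see \cite{cc}. The drift does not appear in the $L^2$ energy identity for this equation or for its adjoint. Nash's argument therefore gives
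\begin{equation}\label{nash}
\|w(t)\|_\infty\le C(\nu t)^{-1/s}\|w(0)\|_1,
\end{equation}
with $C$ independent of $u$.

For a smooth solution of \eqref{ns} and $j>0$, the commutator estimate of Kato and Ponce \cite{kp} gives
\[
\frac d{dt}\|u\|_{H^j}^2+2\nu\|(-\Delta)^{s/2}u\|_{H^j}^2\le C_j\|\nabla u\|_{2/s}\,\|u\|^2_{W^{j,4/(2-s)}} .
\]
We have $\|\nabla u\|_{2/s}\le C\|\omega\|_{2/s}$ and $H^{j+s/2}\subset W^{j,4/(2-s)}$. By interpolation,
\begin{equation}\label{Hj}
\frac d{dt}\|u\|_{H^j}^2+\nu\|u\|_{H^{j+s}}^2\le C_{j,\nu}\big(1+\|\omega\|_{2/s}^2\big)\|u\|_{H^j}^2 .
\end{equation}
Since $\|\omega\|_{2/s}$ does not increase, data in $H^\infty=\bigcap_jH^j$ generate global smooth solutions. The $L^2$ estimate for the difference of two such solutions shows that they are unique and depend continuously on the data.

\begin{lemma}\label{lem-comp}
Let $u_0^n\in H^\infty$ be divergence-free, with $u_0^n\to u_0$ in $L^2$ and with vorticities bounded in $L^1+L^{2/s}$. Then a subsequence of the smooth solutions $u^n$ converges in $C^\infty_{\rm loc}(\R^2\times(0,\infty))$ to a Leray--Hopf solution $u$ with datum $u_0$. This solution belongs to $C([0,\infty);L^2)\cap C^\infty((0,\infty);H^\infty)$ and satisfies \eqref{energy} with equality.
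\end{lemma}

\begin{proof}
By \eqref{nash}, $\|\omega^n(t)\|_{2/s}$ is bounded uniformly in $n$ for $t$ away from $0$. The energy identity bounds $u^n$ in $L^2_{\rm loc}([0,\infty);H^s)$. We apply \eqref{Hj} successively with $j=s,2s,\dots$. This bounds $u^n$ in every $H^j$ on compact subintervals of $(0,\infty)$, and the equation then bounds the time derivatives. So a subsequence converges as stated.

The fields $\partial_tu^n$ are bounded in $L^\infty((0,\infty);H^{-3})$. Hence the limit attains $u_0$ weakly. It satisfies \eqref{energy} by lower semicontinuity, and it follows that $u(t)\to u_0$ strongly in $L^2$ as $t\to0$. By smoothness, the energy equality holds on $[t_1,t]$ for every $t_1>0$, and we let $t_1\to0$.
\end{proof}

\section{}\label{appB}

\begin{proof}[Proof of Theorem \ref{teo2}]
Let $u$ be the solution given by Lemma \ref{lem-comp} for mollifications of $u_0$. We split the vorticities of the smooth solutions by means of the linear equation, according to $\omega_0=\omega^1+\omega^2$. By interpolation between $L^1$ and $L^\infty$, the first part has norm at most $Cc_s$ in $L^{1/s,\infty}$ for all times. The second part is bounded in $L^{2/s}$. The Calder\'on--Zygmund inequality gives the same bounds for the corresponding parts of $\nabla u^n$.

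We now use H\"older's inequality in Lorentz spaces, the embeddings $\dot H^s\subset L^{2/(1-s),2}$ and $\dot H^{s/2}\subset L^{4/(2-s)}$, and Fatou's lemma. If $c_s$ is small, we obtain
\begin{equation}\label{form}
\int_{\R^2}|\nabla u(t)|\,|w|^2\,dx\le\|(-\Delta)^{s/2}w\|_2^2+C_0\|w\|_2^2\qquad\text{for all }w\in H^s,\ t>0,
\end{equation}
where $C_0$ depends on $\omega^2$.

Let $\tilde u$ be any Leray--Hopf solution with datum $u_0$, and put $w=\tilde u-u$. We test the equation of $\tilde u$ with $u$ on $[t_1,t]$ and let $t_1\to0$. The nonlinear term converges by \eqref{form}. Combining the result with \eqref{energy} for $u$ and for $\tilde u$, we get
\[
\|w(t)\|_2^2+2\int_0^t\|(-\Delta)^{s/2}w\|_2^2\,dt'\le2\int_0^t\!\!\int_{\R^2}|\nabla u|\,|w|^2\,dx\,dt' .
\]
By \eqref{form} and Gronwall's inequality, $w=0$.

If $\omega_0\in L^{1/s}$, the hypothesis is satisfied by taking for $\omega^2$ the restriction of $\omega_0$ to the set $\{|x|\le R,\ |\omega_0|\le R\}$, with $R$ large.
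\end{proof}

\end{document}
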